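# Edgeworth expansion and mod-Gaussian convergence for the 2D directed polymer up to criticality

Claude

*Autonomous unpublished manuscript*

**Abstract.** The log-partition function of the subcritical two-dimensional directed polymer is asymptotically Gaussian. We compute the first correction to this limit. It has exact order $1/\log N$ and an explicit coefficient involving $\log(4/3)$. Our error bound is uniform through the quasi-critical regime and the critical window. In the critical window we prove that $(\log N)^{-z(z-1)/2}\,\mathbb E W_N^z$ converges to a universal function of the complex variable $z$. This gives exact moment asymptotics, convergence of all recentred cumulants of $\log W_N$, and a central limit theorem with error $O((\log\log N)^{-3/2})$. The disorder need not be Gaussian.

## 1. Introduction

Let $S$ be simple random walk on $\mathbb Z^2$, with expectation $E$. Put $p_n(x)=P(S_n=x)$, $q_n=p_{2n}(0)$ and $R_n=q_1+\dots+q_n$. Let $\omega(n,x)$ be i.i.d. with mean $0$, variance $1$, and $\mathbb E e^{\beta_0|\omega|}<\infty$ for some $\beta_0>0$. Set
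$$\xi=\frac{e^{\beta\omega}}{\mathbb Ee^{\beta\omega}}-1,\qquad \sigma^2=\mathbb E\xi^2,\qquad W_N=E\prod_{n=1}^N\big(1+\xi(n,S_n)\big).$$
There are three regimes of interest.

* **Subcritical:** $\beta=\hat\beta/\sqrt{R_N}$ with $\hat\beta\in(0,1)$.
* **Quasi-critical:** $\sigma^2R_N=1-\vartheta_N/\log N$ with $1\ll\vartheta_N\ll\log N$.
* **Critical:** $\sigma^2R_N=1+(\theta+o(1))/\log N$ with $\theta\in\mathbb R$.

### Previous results

In the subcritical regime, Caravenna, Sun and Zygouras [CSZ17] proved
$$\log W_N\Rightarrow\mathcal N(-\lambda^2/2,\lambda^2),\qquad\lambda^2=-\log(1-\hat\beta^2).\tag{1.1}$$
Other proofs are due to Caravenna and Cottini [CC] and to Cosco and Donadini [CD]. Moments also converge [LyZ, CZ]. In the quasi-critical regime, [CSZ25] proves log-normality for spatial averages of bounded variance, and [CN] gives moment bounds.

In the critical window, the point-to-plane partition functions, viewed as a random measure on the even sublattice rescaled by $\sqrt{N/2}$, converge in law in the vague topology [CSZ23, Theorem 1.1]. The limit $\mathscr Z^\theta$ is the time-one marginal of the stochastic heat flow, normalised to have Lebesgue mean. It does not depend on the law of $\omega$. Write
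$$\mathscr W_\varepsilon=\int (2\pi\varepsilon)^{-1}e^{-|x|^2/2\varepsilon}\,\mathscr Z^\theta(dx).$$
The strongest one-point results at criticality that I know of are the following.

* Gu and Tsai [GT] proved that $\log\mathscr W_\varepsilon$ satisfies a central limit theorem with variance $\log\log\varepsilon^{-1}$ and centring $-(\frac12+o(1))\log\log\varepsilon^{-1}$.
* Liu and Xie [LX], following [LiZ, H, BTZ], showed that the $p$-th moment of the normalised mass of an $\varepsilon$-ball is $(\log\varepsilon^{-1})^{p(p-1)/2}$ up to constant factors, for all real $p$.
* For Gaussian disorder, Berger et al. [B+] constructed the critical KPZ process and showed that $\mathbb E\log W_N=-\frac12\log\log N+O(1)$.

To my knowledge, the rate of convergence in (1.1) was not known, nor was any rate at criticality. It was also not known whether the bounded factors and $O(1)$ terms above converge.

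### New results

Define
$$a_n=\sigma^{-2}-R_n,\quad A_n=a_n\vee1,\quad g_n=\frac1{A_n},\quad v_n=\log\frac{g_n}{\sigma^2},\quad \kappa=\frac{\log(4/3)}\pi,\quad\delta=\frac1{10}.$$
Thus $v_n=-\log(1-\sigma^2R_n)$ when $a_n\ge1$. Fix $\Theta\ge0$, and call $n$ *admissible* if $a_n\ge-\Theta$. This covers all three regimes. In the critical window $a_N\to-\theta/\pi$, and $v_N-\log\log N$ converges.

**Theorem A (Edgeworth expansion).** Fix $v_*>0$. Uniformly over small $\beta$, admissible $N$ with $v:=v_N\ge v_*$, and $x\in\mathbb R$,
$$\mathbb P\Big(\frac{\log W_N+v/2}{\sqrt v}\le x\Big)=\Phi(x)-\kappa(g_N-\sigma^2)\,\Phi'(x)\Big(\frac2{\sqrt v}-\frac{3x}v+\frac{x^2-1}{v^{3/2}}\Big)+O\Big(\frac{g_N^{1+\delta}}{\sqrt v}\Big).$$
Here $\Phi$ is the standard normal distribution function.

**Corollary B (rates).** Let $d_N$ be the Kolmogorov distance between the law of $\log W_N$ and $\mathcal N(-v_N/2,v_N)$.

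1. In the subcritical regime,
$$d_N\log N\to\log\frac43\cdot\frac{\hat\beta^4}{1-\hat\beta^2}\cdot\max_x\Phi'(x)\Big|\frac2\lambda-\frac{3x}{\lambda^2}+\frac{x^2-1}{\lambda^3}\Big|.$$
No sequence of Gaussian laws is within $o(1/\log N)$. The Kolmogorov rate in (1.1) is exactly of order $1/\log N$ if $\mathbb E\omega^3=0$, and exactly of order $1/\sqrt{\log N}$ otherwise.
2. In the quasi-critical regime, $d_N\sim 2\log(4/3)/(\vartheta_N\sqrt{2\pi v_N})$.
3. In the critical window, $d_N=O((\log\log N)^{-1/2})$.

Let $\mathbb H=\{\operatorname{Re}z\ge0\}$ in general, and $\mathbb H=\mathbb C$ if $\omega$ is Gaussian.

**Theorem C (complex moments).**

1. Uniformly over small $\beta$, admissible $N$ and $z$ in compact subsets of $\mathbb H$,
$$\mathbb EW_N^z=e^{z(z-1)v_N/2}\Big(1+\kappa(g_N-\sigma^2)\,z(z-1)(z-2)+O(|z|g_N^{1+\delta})\Big).$$
2. In the critical window there is a function $\Psi_\theta$, depending only on $\theta$ and positive on the real axis, such that locally uniformly on $\mathbb H$,
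$$\lim_{N\to\infty}\frac{\mathbb EW_N^z}{(\log N)^{z(z-1)/2}}=\lim_{\varepsilon\to0}\frac{\mathbb E\mathscr W_\varepsilon^z}{(\log\varepsilon^{-1})^{z(z-1)/2}}=\Psi_\theta(z).$$
3. In the critical window, let $c_{k,N}$ be the $k$-th cumulant of $\log W_N$. Then $c_{1,N}+\frac12\log\log N$, $c_{2,N}-\log\log N$, and $c_{k,N}$ for each $k\ge3$, converge to limits depending only on $\theta$. Uniformly in $x$,
$$\mathbb P\Big(\frac{\log W_N-c_{1,N}}{\sqrt{c_{2,N}}}\le x\Big)=\Phi(x)-\frac{c_{3,N}}{6c_{2,N}^{3/2}}(x^2-1)\Phi'(x)+O\big((\log\log N)^{-2}\big).$$

Part 2 is mod-Gaussian convergence in the sense of [JKN]. We do not obtain a closed formula for $\Psi_\theta$.

### Method and credit

We derive a recursion for $\mathbb EW^z$ across time scales. Its additive error is smaller than every power of the coupling $g_n$, and its coefficients are computed from four moments on short windows.

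Factorisation over time scales comes from [CSZ17, CD] and was taken to criticality in [GT]. For Gaussian disorder, two-time factorisations and determinants like that of Lemma 4 appear in [B+, CNZ]. Our proof of that lemma uses only second moments and the classical exterior-square argument for products of random matrices. Section 3 follows the diagram methods of [CSZ19, CZ, CN, LiZ]. Lemma 5 adapts a stopping-time argument of Junk [J], together with the erasure of noise used in [CSZ25].

Two results on polymers are used without proof. One is the convergence theorem of [CSZ23] stated above, needed only for parts 2 and 3 of Theorem C. The other is an inequality of [LX], needed only when $\operatorname{Re}z<0$.

## 2. Second moments

All times below are admissible. Constants in $\lesssim$ and $O(\cdot)$ depend only on the law of $\omega$, on $\Theta$, and on fixed parameters such as $h,K,\varepsilon$. We take $\beta$ small in terms of the same data. Then $\mathbb E|\xi|^h\lesssim\sigma^h$ and $\mathbb E(1+\xi)^{-1}\le2$. The exponent $K$ may always be taken arbitrarily large. We write $\|\cdot\|_h$ for the $L^h(\mathbb P)$ norm and $|\cdot|_1,|\cdot|_2$ for the $\ell^1,\ell^2$ norms.

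We use the standard estimates $q_n\le1/(\pi n)$ and
$$p_n(x)=\frac2{\pi n}e^{-|x|^2/n}+O(n^{-2})\quad\text{for $x$ with the parity of $n$}.\tag{2.1}$$
In particular $\log\frac{n+1}{m+1}=\pi(a_m-a_n)+O(1)\lesssim A_m$ for $m\le n$. The sequence $a_n$ decreases in steps of at most $1/4$.

For finitely supported $f$, put $\langle f\rangle=\sum_x f(x)$, $P_jf=p_j*f$ and
$$Z_{m,n}f(y)=\sum_xf(x)\,E\Big[\prod_{m<r\le n}(1+\xi(r,S_r))\,\mathbf 1_{S_n=y}\,\Big|\,S_m=x\Big].$$
Let $W_{m,n}=\langle Z_{m,n}p_m\rangle$ and $X_{m,n}=\log W_{m,n}$. These depend only on the noise at times in $(m,n]$, and $W_N=W_{0,N}$.

Let $p^2$ denote the space-time function $p_j(y)^2\mathbf 1_{j\ge1}$, and set
$$G(j,y)=\sum_{k\ge0}\sigma^{2k+2}(p^2)^{*k}(j,y),\qquad G(j)=\sum_yG(j,y),\qquad\bar G(n)=\sum_{j=0}^nG(j).$$
Given the times in the convolution, $y$ is a sum of independent symmetric vectors with laws $p_i^2/q_i\lesssim p_i$. Hence
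$$\sum_yG(j,y)|y|^4\lesssim j^2G(j).\tag{2.2}$$
With $u_r=P_1Z_{m,r-1}f$, we have the orthogonal decomposition
$$Z_{m,n}f=P_{n-m}f+\sum_{m<r\le n}\sum_yu_r(y)\,\xi(r,y)\,P_{n-r}\mathbf 1_y.\tag{2.3}$$
Iterating it gives
$$\sigma^2\mathbb Eu_r(y)^2=\sum_{m<s\le r}\sum_x(P_{s-m}f)(x)^2\,G(r-s,y-x),\tag{2.4}$$
$$\operatorname{Var}\langle Z_{m,n}f\rangle=\sum_{s=1}^{n-m}|P_sf|_2^2\,\bar G(n-m-s).\tag{2.5}$$

**Lemma 1.**

(a) For each $B\ge1$ there is $\mu$ such that $\Gamma(s):=\sum_{j\le s}e^{-\mu j/n}G(j)\le4\pi/(B+\log(n/s))$ for $1\le s\le n$.

(b) $\bar G(n)\lesssim g_n$, and $G(j)\le\bar G(j)^2/(\pi j)$ for $j\ge1$.

(c) $\sum_{j\le n}G(j)(R_n-R_{n-j})\lesssim g_n^2$. If $a_n\ge1$, then $\bar G(n)=g_n+O(g_n^3)$.

*Proof.* (a) A geometric series gives $\Gamma(s)\le1/D$, where $D=\sigma^{-2}-\sum_{i\le s}e^{-\mu i/n}q_i$, provided $D>0$. If $n\ge\mu$, then
$$D\ge a_n+\tfrac12\big(R_n-R_{\lfloor s\wedge(n/\mu)\rfloor}\big)\ge\frac{\log(n/s)+\log\mu}{4\pi}-\Theta-C,$$
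so a large $\mu$ suffices. If $n<\mu$, it suffices that $\beta$ is small.

(b) The same series with $\mu=0$ gives $\bar G(n)\le1/a_n$ if $a_n\geq 1$. Otherwise use (a). The generating functions satisfy $\hat G=(\sigma^{-2}-\hat q)^{-1}$, so $\hat G'=\hat q'\hat G^2$. Thus $jG(j)=\sum_iiq_i\,(G*G)(j-i)\le\bar G(j)^2/\pi$.

(c) The first claim follows from (b) and $\sum_{j=1}^n(R_n-R_{n-j})/j\lesssim1$. Summing $\sigma^{-2}G=\mathbf 1_0+q*G$ up to $n$ gives $a_n\bar G(n)=1-\sum_{j\le n}G(j)(R_n-R_{n-j})$, which proves the second. ∎

By (2.5) and the Paley–Zygmund inequality,
$$\mathbb EW_{m,n}^2\lesssim A_m/A_n,\qquad\mathbb P(W_{m,n}\ge1/2)\gtrsim A_n/A_m.\tag{2.6}$$

## 3. Higher moments

Fix an integer $h\ge2$ and insert the chaos expansion
$$W_{m,n}=\sum_{T\subset(m,n]}E\prod_{r\in T}\xi(r,S_r)$$
into $\mathbb EW_{m,n}^h$. The result is a sum over *diagrams*. A diagram is a set of times in $(m,n]$, called vertices. Each vertex carries a nonempty family of disjoint blocks $I\subset\{1,\dots,h\}$ with $|I|\ge2$.

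The weight of a diagram is the product of $\mathbb E\xi^{|I|}$ over all blocks, times a probability for $h$ independent walks. This is the probability that, at each vertex, walks in the same block coincide and different blocks occupy different sites. The centred moment $\mathbb E(W_{m,n}-1)^h$ is the sum over the diagrams in which every walk appears.

Call a vertex *simple* if it carries a single pair, and label it by that pair. Proceeding in time order, label each other vertex by a pair that lies in one of its blocks and differs from the preceding label, using a fixed rule. A *run* is a maximal string of consecutive vertices with the same label. Only the first vertex of a run can be non-simple. The *degree* of a run is the number of walks in its first vertex, and the degree of a diagram is the sum over its runs. If every walk appears, the degree is at least $h$.

Suppose run $i$ has degree $d_i$, starts $t_i$ steps after the end of run $i-1$ (after time $0$ if $i=1$), and lasts $j_i\geq 0$ steps. Put $\tau_i=t_i+j_i$ and $\tau_0=m+1$. Given these data and the families at the first vertices, the diagrams with $k$ runs have total absolute weight at most
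$$\prod_{i=1}^k\frac{C\sigma^{d_i-2}\,G(j_i)}{\tau_{i-1}+t_i}.\tag{3.1}$$

To see this, keep at each vertex only the constraint that the labelled pair coincides, and integrate backwards. The first vertex of the last run has weight $O(\sigma^{d_k})$, and its later vertices sum to $G(j_k)/\sigma^2$. For $k\ge2$, some walk belongs to label $k$ but not to label $k-1$. Its last $\tau_{k-1}+t_k$ increments before run $k$ are independent of all earlier retained constraints. So the collision that starts run $k$ has conditional probability at most $C/(\tau_{k-1}+t_k)$. For $k=1$ use $t_1\ge\tau_0$.

**Lemma 2.** Let $m<n$ and $\bar\ell=1+a_m-a_n$.

(a) $\mathbb EW_{m,n}^h\lesssim A_m^{C}$ for some $C=C(h)$.

(b) If $g_n\bar\ell$ is small enough in terms of $h$, then for fixed $D$ the diagrams of degree at least $D$ have total absolute weight $O((g_n\bar\ell)^{D/2})$. In particular $\|W_{m,n}-1\|_h\lesssim(g_n\bar\ell)^{1/2}$.

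(c) If $m=r_0<\dots<r_J=n$ has gaps at most $b$, then $\sum_i\mathbb E(W_{m,r_i}-W_{m,r_{i-1}})^4\lesssim(b/(m+1))^{1/4}$.

*Proof.* Since $\sum j_i\le n$, we may replace $G(j)$ by $e^{-\mu j/n}G(j)$ in (3.1) at the cost of one factor $e^\mu$. The sum over times is then controlled by the iterates of
$$\mathcal Kf(\tau)=\sum_{t\ge1,\ j\ge0,\ t+j\le n}\frac{e^{-\mu j/n}G(j)}{\tau+t}f(t+j).$$

(a) Let $M\ge2$, $L(\tau)=2M+\log(n/\tau)$ and $f=L^M\ge1$. Take $\mu$ from Lemma 1(a) with $B=2M$. Then
$$\sum_{j\le n}e^{-\mu j/n}G(j)f(t\vee j)=\Gamma(n)f(n)+\int_t^n\Gamma(s)|f'(s)|\,ds\le12\pi L(t)^{M-1}.$$
Also $\sum_{t\le n}L(t)^{M-1}/(\tau+t)\le2L(\tau)^M/M$. For $t>\tau$ this follows by comparison with an integral, and for $t\le\tau$ from $L(t)^{M-1}\le L(\tau)^{M-1}(\tau/t)^{1/2}$. Hence $\mathcal Kf\le24\pi f/M$. For large $M$ the sum over $k$ is geometric and is $O(f(m+1))=O(A_m^M)$.

(b) For $0<\varepsilon\le\frac12$ we have
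$$\sum_{t\ge1}\frac{t^{-\varepsilon}}{\tau+t}\le \frac{C\tau^{-\varepsilon}}{\varepsilon}\tag{3.2}$$
with an absolute constant. Take $\mu=0$, $\varepsilon=1/(2\bar\ell)$ and $f(\tau)=(n/\tau)^\varepsilon\ge1$. Then $\mathcal Kf\lesssim g_n\bar\ell f$ and $f(m+1)\lesssim1$. As $\sigma^2\le g_n$, a run of degree $d$ costs at most $C(g_n\bar\ell)^{d/2}$. Summing the geometric series proves the claim.

(c) Here $h=4$. The sum is over the diagrams in which the last appearances of all four walks lie in a common interval $(r_{i-1},r_i]$.

If the last run has degree less than $4$, then some walk last appears in an earlier run, so $t_k\le b$. If it has degree $4$, keep one more constraint at its first vertex, on a walk outside its label. This gains a factor $C/t_k$.

In both cases we may insert $C(b/t_k)^{1/4}$ in (3.1). Sum backwards using (3.2) with $\varepsilon=\frac14$. Each run costs $C\Gamma(n)$, which is less than $\frac12$ for large $B$. ∎

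**Lemma 3.** Let $g=g_n$ be small, and suppose $\ell=a_m-a_n$ satisfies $1+\ell\le g^{-1/5}$. Put $U=W_{m,n}-1$, $V=g\ell$ and $\eta=g^2+g^{3/2}/(m+1)$. Then $\mathbb E|U|^5\lesssim\eta$, and
$$\mathbb EU^2=V+O(\eta),\qquad\mathbb EU^3=3V^2+6\kappa g^2\ell+O(\eta),\qquad\mathbb EU^4=3V^2+O(\eta).$$

*Proof.* By (2.5), $\mathbb EU^2=\sum_{j\le n}G(j)(R_{n-j}-R_m)_+$, so Lemma 1(c) gives the second moment. Since $(g\bar\ell)^{5/2}\le g^2$, Lemma 2(b) bounds $\mathbb E|U|^5$ and all diagrams of degree at least $5$.

A diagram consisting of one run with a non-simple first vertex has two constraints at that vertex. Such diagrams contribute $O(\sigma g\sum_{t>m}t^{-2})=O(\eta)$.

There remain the diagrams with two runs of simple vertices, starting at times $s<r$ in $(m,n]$. For both $h=3$ and $h=4$ there are six choices of labels. So $\mathbb EU^h=6D_h+O(\eta)$, where
$$D_3=\sum_{s<r}\sum_{j<r-s}\sum_{x,y}p_s(x)^2G(j,y)\,p_{2r-s-j}(x+y)\,\bar G(n-r),$$
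$$D_4=\sum_{s<r}q_sq_r\,\bar G(r-s-1)\,\bar G(n-r).$$

For $j\ge1$, (2.1) gives $|p_{2r-s-j}(x+y)-p_{2r-s}(x)|\lesssim r^{-1}(j/r+|y|/\sqrt r)$. By (2.2) and $G(j)\lesssim g^2/j$, replacing the first kernel by the second changes $D_3$ by $O(g^3\bar\ell^2)$.

Lemma 1 also gives $\bar G(k)=g+O(g^2\log\frac{2n}{k+1})$ for $k<n$. So replacing both factors $\bar G$ by $g$ costs $O(g^3\bar\ell^3)=O(\eta)$ in each sum. As $\sum_{s<r}q_sq_r=\ell^2/2+O(1)$, we get $D_4=V^2/2+O(\eta)$.

Finally, (2.1) and a Gaussian summation give
$$\sum_xp_s(x)^2p_{2r-s}(x)=\frac1{\pi^2s(r-s/4)}+O\Big(\frac1{s^2r}\Big)=q_sq_r+\frac1{\pi^2r(4r-s)}+O\Big(\frac1{s^2r}\Big).$$
We have $\sum_{m<s<r}(4r-s)^{-1}=\log\frac43+O(\frac{m+1}r)$. So the middle term sums to $\kappa\ell+O(1)$, and the last term sums to $O(\bar\ell/(m+1))$. Thus $D_3=V^2/2+\kappa g^2\ell+O(\eta)$. ∎

## 4. Loss of memory

**Lemma 4.** There are $\gamma>0$ and $A_*$ such that, if $m\le r\le s\le n$ and $a_s\ge A_*$, then
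$$\mathbb E\,|W_{m,n}W_{r,s}-W_{m,s}W_{r,n}|\lesssim A_m^2\,e^{-\gamma(a_r-a_s)}.$$

*Proof.* We may assume $r>m$. For $k\ge1$ put $w_k(x)=(1+|x|/\sqrt k)^4$ and
$$|f|_{(k)}^2=\sum_xw_k(x)f(x)^2,\qquad\|f\|_{(k)}^2=\sum_{j=1}^k|P_jf|_{(k)}^2.$$
Let $H_k$ be the space of finitely supported functions on the sites with the parity of $k$, with the Euclidean norm $\|\cdot\|_{(k)}$.

The weight $w_k$ is submultiplicative. The usual bounds on $p_j$ and its gradient give, for $1\le j\le2k$,
$$|P_jf|_{(k)}\lesssim|f|_{(k)},\qquad|P_j\mathbf 1_x|_{(k)}^2\lesssim\frac{w_k(x)}j,\qquad|P_j(\mathbf 1_x-\mathbf 1_{x'})|_{(k)}\lesssim\frac{|x-x'|}k.\tag{4.1}$$
In the last bound $j\ge k/2$, and $x,x'$ have the same parity and norm at most $\sqrt k$.

*Step 1: a priori bounds.* Let $\|f\|_{(k)}=1$. For some $j_0\le k$, the function $f_0=P_{j_0}f$ satisfies $|f_0|_{(k)}\le k^{-1/2}$. By Cauchy–Schwarz, $|\langle f\rangle|\le|f_0|_1\lesssim1$. Consequently $|P_jf|_2^2\lesssim1/j$ for $j\ge k$, and (2.5) gives
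$$\mathbb E\langle Z_{k,n}f\rangle^2\lesssim A_k\|f\|_{(k)}^2.\tag{4.2}$$

Next let $\Lambda_k(i)=\log\frac{2k}{i+1}$ for $0\le i<k$. By (4.1), $\|P_i\mathbf 1_y\|_{(k)}^2\lesssim w_k(y)\Lambda_k(i)$. Splitting at $j=i/2$ and using Lemma 1(b) gives $\sum_{j\le i}G(j)\Lambda_k(i-j)\lesssim g_k\Lambda_k(i)$. Hence (2.2)–(2.4) yield, for any $f$ and $m'<k$,
$$\mathbb E\|Z_{m',k}f-P_{k-m'}f\|_{(k)}^2\lesssim g_k\sum_{m'<t\le k}|P_{t-m'}f|_{(k)}^2\,\Lambda_k(k-t).\tag{4.3}$$
Since $\|p_r\|_{(r)}\lesssim1$, it follows that $\mathbb E\|Z_{m,r}p_m\|_{(r)}^2\lesssim A_m$.

*Step 2: contraction on functions of total mass zero.* Let $L\ge4$ be an integer and let $f\in H_k$ have norm $1$. We claim that, with $C$ independent of $L$,
$$\big(\mathbb E\|Z_{k,Lk}f\|_{(Lk)}^2\big)^{1/2}\le C\Big(|\langle f\rangle|+L^{-1/3}+(Lg_{Lk})^{1/2}\Big).\tag{4.4}$$

Apply (4.3) on $(k,Lk]$. The first $k$ terms of the sum total $O(1)$. In the other terms $|P_{t-k}f|^2_{(Lk)}\lesssim|f_0|_{(k)}^2\le1/k$, so they total $O(L)$. This gives the last term of (4.4).

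The squared norm of the mean, $\|P_{(L-1)k}f\|_{(Lk)}^2$, is a sum of $Lk$ terms $|P_jf_0|_{(Lk)}^2$ with $Lk/2\le j\le2Lk$. Write $f_0=f_1+f_2$, where $f_1$ is the restriction to $|x|\le\sqrt{Lk}$. Comparing weights and using Cauchy–Schwarz,
$$|f_2|_{(Lk)}\lesssim L^{-1}k^{-1/2},\qquad|f_2|_1\lesssim L^{-1/2},\qquad\sum_x(1+|x|)|f_1(x)|\lesssim\sqrt{k\log L}.$$
Choose $x_0$ of the appropriate parity with $|x_0|\le1$, and write $f_1=\langle f_1\rangle\mathbf 1_{x_0}+\sum_xf_1(x)(\mathbf 1_x-\mathbf 1_{x_0})$. Then (4.1) gives
$$\sqrt{Lk}\,|P_jf_0|_{(Lk)}\lesssim|\langle f\rangle|+\sqrt{(\log L)/L}.$$
This proves (4.4).

*Step 3: contraction of areas.* Let $\operatorname{area}_k(f,f')$ be the area of the parallelogram spanned by $f,f'$ in $H_k$. Every plane in $H_k$ has an orthonormal basis $e,e'$ with $\langle e'\rangle=0$. On that plane, $Z_{k,Lk}$ multiplies areas by at most $\|Z_{k,Lk}e\|_{(Lk)}\|Z_{k,Lk}e'\|_{(Lk)}$. Choose $L$ large and then $A_*$ large. By (4.4) and Cauchy–Schwarz,
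$$\mathbb E\operatorname{area}_{Lk}(Z_{k,Lk}f,Z_{k,Lk}f')\le\tfrac12\operatorname{area}_k(f,f')\quad\text{if }a_{Lk}\ge A_*.$$

Let $J=\lfloor\log_L(s/r)\rfloor$, $k=L^Jr$, $u=Z_{m,k}p_m$ and $u'=Z_{r,k}p_r$. Independence of disjoint time intervals and Step 1 give $\mathbb E\operatorname{area}_k(u,u')\lesssim A_m^{1/2}2^{-J}$. The expression in the lemma equals
$$\langle Z_{k,n}u\rangle\langle Z_{k,s}u'\rangle-\langle Z_{k,s}u\rangle\langle Z_{k,n}u'\rangle.$$
This is an alternating bilinear form in $(u,u')$ whose coefficients are independent of $(u,u')$. Evaluate it on an orthonormal basis of their span and use (4.2). Its conditional $L^1$ norm is $O(A_k\operatorname{area}_k(u,u'))$. Since $\log(s/r)\ge\pi(a_r-a_s)$, the lemma follows. ∎

## 5. Lower tails

To take logarithms in Lemma 4 we need a lower-tail bound that holds for general disorder up to criticality.

**Lemma 5.** Let $A\ge A_m$ and $1\le y\le A^{1/4}$. Suppose that $\mathbb P(W_{m',n'}\ge e^{-y})\ge1/y$ whenever $m'\le n'\le n$ and $A_{m'}\le40A$. Then $\mathbb P(X_{m,n}<-y^4)\lesssim e^{-y/4}$.

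*Proof.* We may assume that $y$ is large. Then $n\le(m+1)e^{4A}$. Put $x=y^4\le A$, and
$$(b,b')=\begin{cases}(\lceil me^{-30A}\rceil,\lceil me^{-80A}\rceil)&\text{if }m\ge e^{100A},\\(1,0)&\text{otherwise.}\end{cases}$$
In both cases $A_{b'}\le40A$. Let $m=r_0<\dots<r_J=n$ have gaps $b$, except that the last may be shorter. Let $\mathcal F_i$ be generated by the noise up to time $r_i$, so that $M_i=W_{m,r_i}$ is a martingale. Let $W^{(i)}$ be $W_{m,n}$ with $\xi$ set to zero at the times in $(r_i,r_i+b']$.

Given $\mathcal F_i$, the ratio $W^{(i)}/M_i$ either equals $1$ or is a convex combination of variables distributed as $W_{b',n-r_i}$. The total weight of those that are at least $e^{-y}$ has mean at least $1/y$. So this weight is at least $1/(2y)$ with probability at least $1/(2y)$. Hence
$$\mathbb P(W^{(i)}\ge e^{-2y}M_i\mid\mathcal F_i)\ge1/(2y).\tag{5.1}$$

Let $\tau$ be the first $i$ with $M_i<e^{-x}$, or $J$ if there is none. Define
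$$\mathcal B_1=\{\max_i|W^{(i)}-W_{m,n}|>e^{-2A}\},\qquad\mathcal B_2=\{M_i<e^{-y}M_{i-1}\text{ for some }i\le\tau\}.$$
We claim that $\mathbb P(\mathcal B_1\cup\mathcal B_2)\lesssim xe^{-y/2}$.

*Case $m\ge e^{100A}$.* For $f=p_m$, (2.4) gives $\sigma^2\mathbb E|u_t|_2^2\lesssim1/m$. By (2.3), $\mathbb E|P_sZ_{m,r_i}p_m|_2^2\lesssim m^{-1}\log(2n/s)$ for $1\le s\le n-r_i$. Since $W^{(i)}$ is a conditional expectation of $W_{m,n}$, (2.5) gives
$$\mathbb E(W_{m,n}-W^{(i)})^2\lesssim\sum_{s\le b'}m^{-1}\log(2n/s)\lesssim Ae^{-80A}.$$
As $J\lesssim e^{34A}$, we get $\mathbb P(\mathcal B_1)\lesssim e^{-A}$. On $\mathcal B_2$ some increment of $M$ exceeds $e^{-A}/2$ in absolute value. So Lemma 2(c) gives $\mathbb P(\mathcal B_2)\lesssim e^{-A}$.

*Case $m<e^{100A}$.* Now $\mathcal B_1$ is empty. Write $M_i/M_{i-1}=1+D_i$. Given $\mathcal F_{i-1}$, the variable $D_i$ is a convex combination of independent copies of $\xi$. Let $s_i$ be its conditional variance. Conditionally, $|\mathbb ED_i^3|\lesssim\sigma s_i$, $\mathbb ED_i^4\lesssim s_i^2$, and $\mathbb E(1+D_i)^{-1}\le2$ by Jensen's inequality. Therefore
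$$\mathbb P(1+D_i<e^{-y}\mid\mathcal F_{i-1})\lesssim\min(s_i^2,e^{-y})\le s_ie^{-y/2}.$$
For $i\le\tau$, the increment of $\log(M_i+e^{-x})$ is $\log(1+\alpha D_i)$ with a predictable $\alpha\in[\frac12,1]$. Since $\log(1+u)\le u-u^2/2+u^3/3$, its conditional mean is at most $-s_i/10$. This process starts below $1$ and stays above $-x$. So $\mathbb E\sum_{i\le\tau}s_i\lesssim x$, and the claim follows.

*Iteration.* For $0\le k\le k_*=\lfloor y^3/5\rfloor$, let $\tau_k$ be the first $i$ with $M_i\le e^{-5ky}$, and put $\rho_k=\mathbb P(\tau_k<\infty)$. Let $k<k_*$ and $w=\frac12e^{-(5k+3)y}$.

Off $\mathcal B_2$ we have $M_{\tau_k}\ge e^{-(5k+1)y}$ whenever $\tau_k<\infty$. So (5.1) gives
$$\mathbb P(\tau_k<\infty,\ W_{m,n}\ge w)\ge\rho_k/(2y)-\mathbb P(\mathcal B_1\cup\mathcal B_2).$$
Markov's inequality at time $\tau_{k+1}$ gives $\mathbb P(\tau_{k+1}<\infty,\ W_{m,n}\ge w)\le2e^{-2y}$. Subtracting,
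$$\rho_{k+1}\le\Big(1-\frac1{2y}\Big)\rho_k+Cy^4e^{-y/2}.$$
Hence $\mathbb P(X_{m,n}<-y^4)\le\rho_{k_*}\lesssim e^{-y/4}$. ∎

**Proposition 6.** For all fixed $h$ and $\varepsilon>0$, we have $\|X_{m,n}\|_h\lesssim A_m^\varepsilon$.

*Proof.* Since $\mathbb P(X_{m,n}>u)\le e^{-u}$, only the lower tail matters. Fix $\varepsilon<1/44$.

First suppose that $a_m$ is large and $a_n\ge a_m^{1-\varepsilon}/3$. By (2.6), Lemma 5 applies with $A=a_m$ and $y=a_m^{2\varepsilon}$. It gives
$$\mathbb P(X_{m,n}<-a_m^{8\varepsilon})\lesssim\exp(-a_m^{2\varepsilon}/4).\tag{5.2}$$

Next we show that, for large $A$ and all $m\le n$ with $A_m\le A$,
$$\mathbb P(X_{m,n}\ge-CA^{8\varepsilon})\gtrsim A^{-10\varepsilon}.\tag{5.3}$$
If $A_m\le A^{10\varepsilon}$, this follows from (2.6). Otherwise let $r$ and $s$ be the first times with $a_r\le a_m^{1-\varepsilon}$ and $a_s\le a_m^{1-\varepsilon}/2$. If $n\le s$, use (5.2).

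If $n>s$, then (5.2), Markov's inequality and Lemma 4 show that, outside an event of probability $O(\exp(-A^c))$,
$$W_{m,s}\ge e^{-A^{8\varepsilon}},\qquad W_{r,s}\le e^{A^{8\varepsilon}},\qquad|W_{m,n}W_{r,s}-W_{m,s}W_{r,n}|\le e^{-A^{9\varepsilon}}.$$
So (5.3) for $(r,n)$ implies (5.3) for $(m,n)$, with $C$ increased by $3$. Since $a_r\le a_m^{1-\varepsilon}$, the number of reductions needed is bounded in terms of $\varepsilon$. This proves (5.3).

Finally, (5.3) with $40A$ in place of $A$ allows us to apply Lemma 5 with $y=A^{11\varepsilon}$. Thus $\mathbb P(X_{m,n}<-A^{44\varepsilon})\lesssim\exp(-A^{11\varepsilon}/4)$ for every $A\ge A_m$. Integrating gives $\|X_{m,n}\|_h\lesssim A_m^{44\varepsilon}$, and $\varepsilon$ was arbitrary. ∎

**Lemma 7.** Fix $\varepsilon>0$. Let $A\ge A_m$ and $m\le n_0<\dots<n_k\le n$, with $a_{n_k}\ge A_*$ and $a_{n_{j-1}}-a_{n_j}\ge A^\varepsilon$ for all $j$. Put $Y_j=X_{n_{j-2},n_j}-X_{n_{j-2},n_{j-1}}$. Then
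$$\Big\|X_{m,n}-X_{m,n_1}-\sum_{j=2}^kY_j-\big(X_{n_{k-1},n}-X_{n_{k-1},n_k}\big)\Big\|_2\lesssim A^{-K}.$$

*Proof.* Let $m\le r\le s\le n'$ with $a_s\ge A_*$ and $a_r-a_s\ge A^\varepsilon$. By Lemma 4 and Proposition 6, outside an event whose probability is smaller than any fixed power of $1/A$, the determinant in Lemma 4 is at most $e^{-\gamma A^\varepsilon/2}$ and the logarithms of its four entries are at most $\gamma A^\varepsilon/8$, in absolute value. On the exceptional event use Hölder's inequality and Proposition 6. This gives
$$\|X_{m,n'}-X_{m,s}-(X_{r,n'}-X_{r,s})\|_2\lesssim A^{-K}.$$
Apply this to $(r,s,n')=(n_{j-2},n_{j-1},n_j)$ and to $(n_{k-1},n_k,n)$. Then sum the $k\le A$ estimates. ∎

Write $\omega_j$ for the noise in $(n_{j-1},n_j]$. Then $Y_j$ is a function of $(\omega_{j-1},\omega_j)$. For real $t$, the kernel $e^{itY_j}$ therefore defines an operator $T_j:L^2(\omega_j)\to L^2(\omega_{j-1})$. We use such operators in the next two sections.

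## 6. The recursion for complex moments

Fix $p_0$, and let $z\in\mathbb H$ with $|\operatorname{Re}z|\le p_0$. For fixed $h$,
$$\|W_{m,n}^z\|_h\lesssim A_m^C.\tag{6.1}$$
For $\operatorname{Re}z\ge0$ this is Lemma 2(a). For Gaussian disorder and $p<0$, [LX, Theorem 1.2] gives $\mathbb EW_{m,n}^p\le(\mathbb EW_{m,n}^2)^{p(p-1)/2}$, and we apply (2.6). We also use, for real $x,x'$,
$$|e^{zx}-e^{zx'}|\le|z|\,|x-x'|\,(|e^{zx}|+|e^{zx'}|).\tag{6.2}$$
Put $\varphi_{m,n}=\varphi_{m,n}(z)=\mathbb EW_{m,n}^z$ and
$$F_n=\frac{z(z-1)}2v_n+\kappa z(z-1)(z-2)(g_n-\sigma^2),\qquad Q=|z|(1+|z|)^5,\qquad\eta_m=g_m^2+\frac{g_m^{3/2}}{m+1}.$$

**Proposition 8.** There is $B=B(p_0,K)$ with the following property. If $m\le r\le n$, $A:=a_m\ge B$, $a_m-a_r\le2A^\delta$ and $|z|\le A^\delta$, then
$$\varphi_{m,n}=e^{F_r-F_m+O(Q\eta_m)}\,\varphi_{r,n}+O(|z|A^{-K}).$$

*Proof.* Let $s$ be the first time with $a_s\le a_r-A^\delta$.

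*Step 1: short windows.* We show that for $m\le m'\le n'\le s$,
$$\varphi_{m',n'}=\exp\big(F_{n'}-F_{m'}+O(Q\eta_m)\big).\tag{6.3}$$
Use the notation of Lemma 3 for this window, and note that $\ell\le4A^\delta$. On $\{|U|\le\frac14\}$, the fourth-order Taylor expansion of $(1+U)^z$ has remainder $O(Q|U|^5)$. By Lemma 2(b), the complement has probability $O(A^{-K})$. Its contribution to the expected remainder is $O(Q\eta_m)$, by (6.1), (6.2) and Proposition 6.

Put $c=\binom z2$. Lemma 3 and the identity $3\binom z3+3\binom z4=\binom c2$ give
$$\varphi_{m',n'}=1+cV+\binom c2V^2+\kappa z(z-1)(z-2)g^2\ell+O(Q\eta_m).$$
Since $(1+|z|)^2V$ is small and $(g\bar\ell)^3\lesssim\eta_m$, the logarithm is
$$c\log(1+V)+\kappa z(z-1)(z-2)g^2\ell+O(Q\eta_m).$$
Now $1+V=a_{m'}/a_{n'}=e^{v_{n'}-v_{m'}}$ and $g^2\ell=g_{n'}-g_{m'}+O(\eta_m)$. This proves (6.3), and hence the proposition when $n\le s$.

*Step 2: factorisation.* Suppose $n>s$. We show that
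$$|\varphi_{m,n}\varphi_{r,s}-\varphi_{m,s}\varphi_{r,n}|\lesssim|z|A^{-K}.\tag{6.4}$$
Fix a large integer $k$. Choose $r=n_0<\dots<n_k\le s$ with $a_{n_{j-1}}-a_{n_j}\in[A^{\delta/2},2A^{\delta/2}]$.

Let $\tilde Y_j$ and $\tilde X$ be $Y_j$ and $X_{n_{k-1},n_k}$ truncated to $[-1,1]$. By Lemma 2(b) and Proposition 6, truncation changes them by $O(A^{-K})$ in $L^2$, and $\|\tilde Y_j\|_2\lesssim A^{-1/4}$. Let $T_j$ have kernel $e^{z\tilde Y_j}$. For $m'\in\{m,r\}$ and $n'\in\{s,n\}$ set
$$\zeta_{m'}=\mathbb E[W_{m',n_1}^z\mid\omega_1],\qquad\zeta'_{n'}=e^{-z\tilde X}\,\mathbb E[W_{n_{k-1},n'}^z\mid\omega_k].$$
Lemma 7, (6.1) and (6.2) give
$$\varphi_{m',n'}=\mathbb E\big[\zeta_{m'}\,T_2\cdots T_k\zeta'_{n'}\big]+O(|z|A^{-K}).$$
The functions $\zeta,\zeta'$ have $L^2$ norm $O(A^C)$, with $C$ independent of $k$.

Each $T_j$ has norm $O(1)$. It differs from the rank-one operator with kernel $1$ by $O(|z|A^{-1/4})$ in Hilbert–Schmidt norm. The norm of its exterior square, which is the product of its two largest singular values, is therefore $O(|z|A^{-1/4})$. So the $2\times2$ determinant of the main terms is $O(A^{4C}(|z|A^{-1/4})^{k-1})$. Since $|z|\le A^{1/10}$, a large $k$ gives (6.4).

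By (6.3), $|\varphi_{r,s}|\ge\frac12$. Divide (6.4) by $\varphi_{r,s}$ and apply (6.3) to $\varphi_{m,s}/\varphi_{r,s}$. ∎

We now iterate. Let $m\le r\le n$ with $a_r\ge B$ and $|z|\le a_r^\delta$. Choose $m=m_0<\dots<m_J=r$ so that $\alpha_j=a_{m_j}$ satisfies $\alpha_j-\alpha_{j+1}\in[\alpha_j^\delta,2\alpha_j^\delta]$, except that the last step may be shorter.

For $j<J$ the times $m_j$ grow at least geometrically, so $\sum_{j<J}\eta_{m_j}\lesssim g_r^{1+\delta}$. Also $(1+|z|)^6g_r\lesssim1$. Hence the product of the first $j$ multipliers in Proposition 8 has modulus $O((a_m/\alpha_j)^u)$ for any $u\ge\operatorname{Re}\frac{z(z-1)}2$. Summing the additive errors, with a larger exponent $K$ in Proposition 8, gives
$$\varphi_{m,n}=e^{F_r-F_m+O(Qg_r^{1+\delta})}\,\varphi_{r,n}+O\big(|z|\,g_r^K\,e^{u(v_r-v_m)}\big).\tag{6.5}$$
This is uniform for such $u$ in a bounded set.

## 7. High frequencies

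**Lemma 9.** If $v_N\ge v_*$ and $\sigma^{-\delta}\le|t|\le\sigma^{-10}$, then $|\varphi_{0,N}(it)|\lesssim\sigma^K$.

*Proof.* Let $\ell=\sigma^{-2+\delta}$ and $k=\lfloor\sigma^{-\delta/2}\rfloor$. Choose $0=n_0<\dots<n_k$ with $a_{n_{j-1}}-a_{n_j}\in[\ell,\ell+1]$. Then $\sigma^2R_{n_k}=o(1)$ as $\beta\to0$. Hence $n_k\le N$ and $\bar G(n_k)=(1+o(1))\sigma^2$.

Apply Lemma 7 with $A=\sigma^{-2}$, and let $T_j$ have kernel $e^{itY_j}$. We get
$$|\varphi_{0,N}(it)|\le\|T_2\cdots T_k\|+O(\sigma^K).$$
As $\|T_j\|\le1$, it suffices to prove $\|T_jT_{j+1}\|^2\le\frac12$ for $2\le j<k$. All the $o(1)$ terms below are uniform in $j$ and $t$.

Choose $\mathcal J\subset(n_{j-1},n_j]$ with $t^2\sigma^2\sum_{r\in\mathcal J}q_r\in[1,2]$. This is possible because $t^2\sigma^2\ell\ge\sigma^{-\delta}$ and $n_1\ge e^\ell$. Let a prime denote resampling of the noise at the times in $\mathcal J$, and put $\Xi=Y_j+Y_{j+1}$. The kernel of $T_jT_{j+1}$ is $\mathbb E[e^{it\Xi}\mid\omega_{j-1},\omega_{j+1}]$. The Hilbert–Schmidt bound and Jensen's inequality give
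$$\|T_jT_{j+1}\|^2\le\mathbb E\big|\mathbb E[e^{it\Xi}\mid\text{noise outside }\mathcal J]\big|^2=\mathbb E\cos t(\Xi-\Xi').$$

Up to a term unaffected by the resampling,
$$\Xi=X_{n_{j-2},n_j}+X_{n_{j-1},n_{j+1}}-X_{n_{j-1},n_j}.$$
Let $W$ be any of the three corresponding partition functions. The first-order chaos of $W-W'$ is the same for all three, namely
$$\Delta=\sum_{r\in\mathcal J}\sum_xp_r(x)\big(\xi(r,x)-\xi'(r,x)\big).$$
The chaos terms of $W$ that contain a given time $r\in\mathcal J$ have total second moment at most $\sigma^{-4}G(r)\bar G(n_k)$. By Lemma 1(b), this is at most $(1+o(1))\sigma^2q_r$. The first-order term alone contributes $\sigma^2q_r$. Hence $\|W-W'-\Delta\|_2=o(1/|t|)$.

Since $W,W'\to1$ in probability, $t(\log W-\log W')-t\Delta\to0$ in probability. Therefore $t(\Xi-\Xi')-t\Delta\to0$ in probability.

The variable $t\Delta$ is a sum of independent centred variables. Its variance lies in $[2,4]$, and the third absolute moments of the summands total $O(|t|\sigma/n_1)=o(1)$. Lyapunov's theorem gives $\mathbb E\cos t(\Xi-\Xi')\le e^{-1}+o(1)<\frac12$. ∎

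## 8. Proofs of the main results

### Theorem C, part 1

Let $z$ range over a compact subset of $\mathbb H$, and enlarge $B$ so that $|z|\le B^\delta$. Put
$$\psi_{m,n}(z)=e^{-z(z-1)(v_n-v_m)/2}\varphi_{m,n}(z).$$
For $m\le r\le n$ with $a_r\ge B$, (6.5) with $u=\operatorname{Re}\frac{z(z-1)}2$ reads
$$\psi_{m,n}=\exp\Big(\kappa z(z-1)(z-2)(g_r-g_m)+O(|z|g_r^{1+\delta})\Big)\psi_{r,n}+O(|z|g_r^K).\tag{8.1}$$
If $a_N\ge B$, take $m=0$ and $r=n=N$. Otherwise let $r$ be the last time with $a_r\ge B$. Then $\psi_{r,N}=1+O(|z|)$ by (6.1), (6.2) and Proposition 6. So (8.1) gives $\psi_{0,N}=1+O(|z|)$, which is the claim because $g_N\asymp1$. ∎

The same argument shows that every $\psi_{m,n}$ is $O(1)$. Then (8.1) yields
$$|\psi_{m,n}-\psi_{r,n}|\lesssim g_r\qquad\text{for all }m\le r\le n.\tag{8.2}$$

### Theorem A

Write $z=it$, $g=g_N$ and $\varphi(t)=\varphi_{0,N}(it)$. View the approximation in Theorem A as a function of $-v/2+x\sqrt v$. Its derivative is bounded, and its Fourier–Stieltjes transform is
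$$\chi(t)=e^{z(z-1)v/2}\big(1+\kappa(g-\sigma^2)z(z-1)(z-2)\big).$$
By Esseen's smoothing inequality [F, XVI.3], the error in Theorem A is at most
$$C\int_{|t|\le\sigma^{-10}}\frac{|\varphi(t)-\chi(t)|}{|t|}\,dt+C\sigma^{10}.$$
Since $g\ge\sigma^2$ and $v\le2\log(1/\sigma)$, we have $\sigma^{10}\lesssim g^2/\sqrt v$.

For $|t|\le g^{-\delta}$ we have
$$|\varphi(t)-\chi(t)|\lesssim|t|(1+|t|)^5g^{1+\delta}e^{-t^2v/2}+|t|\,g^Ke^{-\min(t^2,1)v/2}.$$
If $a_N\ge B$, this follows from (6.5) with $m=0$, $r=n=N$ and $u=-\min(t^2,1)/2$. Otherwise $t$ is bounded, and it follows from part 1 of Theorem C. So this range contributes $O(g^{1+\delta}/\sqrt v)$.

The range $g^{-\delta}<|t|\le\sigma^{-\delta}$ is empty unless $a_N<1/\sigma$. In that case let $r$ be the last time with $a_r\ge1/\sigma$, so that $v_r\ge v/3$. Then (6.5) with $u=0$, together with $|\varphi_{r,N}(it)|\le1$, gives
$$|\varphi(t)|\lesssim e^{-t^2v/6}+\sigma^K\qquad\text{for all }|t|\le\sigma^{-\delta}.\tag{8.3}$$
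Lemma 9 covers the remaining $t$. Hence the range $|t|>g^{-\delta}$ contributes at most
$$C\int_{|t|>g^{-\delta}}(1+|t|)^3e^{-t^2v/6}\,dt+C\sigma^{10}\lesssim g^2/\sqrt v.\qquad∎$$

### Corollary B

In the subcritical regime, $v_N\to\lambda^2$ and $(g_N-\sigma^2)\log N\to\pi\hat\beta^4/(1-\hat\beta^2)$. Theorem A then gives the limit of $d_N\log N$.

A Gaussian law within $O(1/\log N)$ of $\mathcal N(-v_N/2,v_N)$ has parameters within $O(1/\log N)$ of those of that law. In the variable $x$, its distribution function is $\Phi(x)+\Phi'(x)(b_N+b_N'x)+o(1/\log N)$ for some numbers $b_N,b_N'$. This cannot reproduce the $x^2$ term in Theorem A, so no Gaussian law is within $o(1/\log N)$.

Next, $\sigma^2=\beta^2+\beta^3\mathbb E\omega^3+O(\beta^4)$, so
$$v_N-\lambda^2=\frac{\hat\beta^2}{1-\hat\beta^2}\,\beta\,\mathbb E\omega^3+O(1/\log N).$$
Together with the previous two paragraphs, this gives both rates in (1.1).

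In the quasi-critical regime, $g_N\sim\pi/\vartheta_N\gg\sigma^2$ and $v_N\to\infty$, so the term $2/\sqrt v$ dominates. In the critical window, $g_N\asymp1$ and $v_N\sim\log\log N$. ∎

### Theorem C, part 2

Fix a small $\varepsilon$ and put $r=2\lfloor\varepsilon N/2\rfloor$. Take $\Theta$ large enough that $2N$ is admissible. Then
$$A_r\to\frac{\log\varepsilon^{-1}-\theta}\pi,\qquad A_N\to A_\infty:=\max(1,-\theta/\pi).$$
By (2.4) and Lemma 1(b),
$$\mathbb E(W_{r,N+r}-W_{r,N})^2=\sum_{N<t\le N+r}\ \sum_{r<s\le t}q_sG(t-s)\lesssim\varepsilon A_r.$$
This is exponentially small in $A_r$. As in Lemma 7, Proposition 6 gives $\|X_{r,N+r}-X_{r,N}\|_2\lesssim g_r^K$. By (6.1) and (6.2), $|\varphi_{r,N+r}-\varphi_{r,N}|\lesssim g_r^K$.

The variable $W_{r,N+r}$ has the law of $\langle Z_{0,N}p_r\rangle$. By [CSZ23], it converges in law to $\mathscr W_\varepsilon$. Here first moments justify approximating the rescaled kernel $p_r$ in $L^1$ by compactly supported test functions.

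By Proposition 6, $\mathscr W_\varepsilon>0$ almost surely. That proposition and (6.1) also give uniform integrability and equicontinuity in $z$. So $\varphi_{r,N+r}(z)\to\mathbb E\mathscr W_\varepsilon^z$ locally uniformly. Now (8.2) gives, on each compact subset of $\mathbb H$,
$$\limsup_{N\to\infty}\ \sup_z\Big|\psi_{0,N}(z)-\Big(\frac{\pi A_\infty}{\log\varepsilon^{-1}-\theta}\Big)^{z(z-1)/2}\mathbb E\mathscr W_\varepsilon^z\Big|\lesssim\frac1{\log\varepsilon^{-1}}.$$
The first term does not depend on $\varepsilon$, and the second does not depend on $N$. So both converge, to the same limit, and this limit depends only on $\theta$. Since $e^{v_N}\sim(\log N)/(\pi A_\infty)$, the two limits in part 2 exist and agree.

For real $p$, Jensen's inequality or (2.6) gives $\varphi_{r,N}(p)\gtrsim g_r$. Hence $\psi_{r,N}(p)\gtrsim g_r^{C(p)}$. In (8.1) take $K>C(p)$, and then fix $\varepsilon$ small. It follows that $\liminf_N\psi_{0,N}(p)>0$, so $\Psi_\theta(p)>0$. ∎

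### Theorem C, part 3

We first show that $t\mapsto\psi_{0,N}(it)$ is bounded in $C^h([-1,1])$ for every $h$.

Choose $0=r_0<\dots<r_J=N$ with $A_{r_j}/A_{r_{j+1}}\in[2,3]$, except that the last ratio may be smaller. Put $f_j(t)=\psi_{r_j,N}(it)-\psi_{r_{j+1},N}(it)$. By (8.2), $\|f_j\|_\infty\lesssim A_{r_j}^{-1}$.

On $[-1,1]$, the normalising factor in $\psi_{r_j,N}$ has modulus at most $A_{r_j}^{1/2}$, and differentiating it produces only powers of $\log A_{r_j}$. Proposition 6 therefore gives $\|f_j\|_{C^{4h}}\lesssim A_{r_j}$. By the Landau–Kolmogorov inequality,
$$\|f_j\|_{C^h}\lesssim\|f_j\|_\infty^{3/4}\|f_j\|_{C^{4h}}^{1/4}\lesssim A_{r_j}^{-1/2}.$$
These bounds have a bounded sum, and $\psi_{0,N}(it)=1+\sum_jf_j(t)$. This proves the claim.

Together with part 2, the claim shows that all derivatives of $\psi_{0,N}(it)$ converge. Since $\psi_{0,N}(0)=1$, the same holds for $\log\psi_{0,N}(it)$ on a fixed interval $|t|\le t_0$. As $v_N-\log\log N$ converges to a limit depending only on $\theta$, the statements about cumulants follow. Moreover, for $|t|\le t_0$,
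$$\mathbb Ee^{it(\log W_N-c_{1,N})}=e^{-c_{2,N}t^2/2}\Big(1+\frac{c_{3,N}}6(it)^3+O(t^4)\Big).$$
In Esseen's inequality this range contributes $O(v_N^{-2})$. By (8.3) and Lemma 9, the range $t_0\le|t|\le\sigma^{-10}$ and the smoothing error contribute $O(e^{-cv_N})$. ∎

## References

* [B+] Q. Berger, F. Caravenna, J. Clark, A. Dunlap, Y. Gu, Z. Liu, S. Nakajima, R. Sun, L.-C. Tsai, Z. Xie, N. Zygouras, *The Critical 2D KPZ Process*, arXiv:2610.31614.
* [BTZ] Q. Berger, N. Turchi, N. Zygouras, *Fractional moments of the Stochastic Heat Flow and 2D directed polymers*, arXiv:2608.13359.
* [CC] F. Caravenna, F. Cottini, *Gaussian limits for subcritical chaos*, arXiv:2112.08242.
* [CD] C. Cosco, A. Donadini, *On the central limit theorem for the log-partition function of 2D directed polymers*, arXiv:2402.14647.
* [CN] C. Cosco, S. Nakajima, *High moments of 2d directed polymers up to quasi-criticality*, arXiv:2503.17232.
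* [CNZ] C. Cosco, S. Nakajima, O. Zeitouni, *Maximum of the two-dimensional directed polymer in the critical window*, arXiv:2610.41989.
* [CSZ17] F. Caravenna, R. Sun, N. Zygouras, *Universality in marginally relevant disordered systems*, Ann. Appl. Probab. 27 (2017).
* [CSZ19] F. Caravenna, R. Sun, N. Zygouras, *On the moments of the (2+1)-dimensional directed polymer and stochastic heat equation in the critical window*, arXiv:1808.03586.
* [CSZ23] F. Caravenna, R. Sun, N. Zygouras, *The critical 2d Stochastic Heat Flow*, Invent. Math. 233 (2023).
* [CSZ25] F. Caravenna, R. Sun, N. Zygouras, *Singularity and regularity of the critical 2D Stochastic Heat Flow*, arXiv:2504.06128.
* [CZ] C. Cosco, O. Zeitouni, *Moments of partition functions of 2D Gaussian polymers in the weak disorder regime I*, arXiv:2112.03767.
* [F] W. Feller, *An Introduction to Probability Theory and Its Applications*, Vol. II, 2nd ed.
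* [GT] Y. Gu, L.-C. Tsai, *Log log fluctuations of the Stochastic Heat Flow*, arXiv:2603.03246.
* [H] J. Huang, *Fractional moments of small-ball masses for the Stochastic Heat Flow*, arXiv:2608.01141.
* [J] S. Junk, *New characterization of the weak disorder phase of directed polymers in bounded random environments*, Comm. Math. Phys. 389 (2022).
* [JKN] J. Jacod, E. Kowalski, A. Nikeghbali, *Mod-Gaussian convergence: new limit theorems in probability and number theory*, Forum Math. 23 (2011).
* [LiZ] Z. Liu, N. Zygouras, *On the moments of the mass of shrinking balls under the critical 2d Stochastic Heat Flow* (2024).
* [LX] Z. Liu, Z. Xie, *Moments comparison inequalities for critical 2d Stochastic Heat Flow, polymers and GMC*, arXiv:2609.12820.
* [LyZ] D. Lygkonis, N. Zygouras, *Moments of the 2d directed polymer in the subcritical regime and a generalisation of the Erdős–Taylor theorem*, arXiv:2109.06115.
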